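\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bfa}{\mathbf a}
\newcommand{\dv}{\operatorname{div}}

\title{Ancient mean curvature flows and central configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We determine the asymptotics of every ancient mean curvature flow in $\R^{n+1}$, $n\ge3$, with finite total curvature, finite mass drop, and entropy less than three. Unless it is a hyperplane, such a flow consists of two parallel sheets joined by $N$ asymptotically congruent catenoidal necks. If $N\ge2$, the centers of the necks, divided by $|t|^{1/n}$, converge to a central configuration of the Newtonian $N$-body problem with equal masses. Conversely, every such configuration occurs. In $\R^3$ we construct two-ended ancient flows with finite total curvature and arbitrary genus.
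\end{abstract}

\maketitle

\section{Introduction}
Let $M_t\subset\R^{n+1}$, $t\in(-\infty,t_*]$, be a smooth family of connected, properly embedded hypersurfaces whose velocity is the mean curvature vector $-H\nu$. Such a family is an \emph{ancient mean curvature flow}. It has \emph{finite total curvature}, respectively \emph{finite mass drop}, if
\[
\sup_{t\le t_*}\int_{M_t}|A|^n\,d\mu<\infty,\qquad\text{respectively}\qquad\int_{-\infty}^{t_*}\int_{M_t}H^2\,d\mu\,dt<\infty .
\]
Its \emph{entropy} is the supremum of $\int_{M_t}(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau}d\mu$ over $t$, $x_0$ and $\tau>0$.

Most classification theorems for ancient flows concern tangent flows at $-\infty$ of multiplicity one; see \cite{ADS,BC,CHH,BL}. Higher multiplicity is understood for curves. Angenent--You \cite{AY} constructed ancient curve shortening flows of finite total curvature from several parallel lines, and Choi--Seo--Su--Zhao \cite{CSSZ} classified all embedded ancient curve shortening flows of finite total curvature.

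In higher dimensions, flows whose blow-down is a multiple hyperplane arise from minimal hypersurfaces. Mramor--Payne \cite{MP} found mean convex examples. Following the compact case \cite{CM}, Han \cite{Han} and Choi--Huang--Lee \cite{CHL} constructed an $I$-parameter family out of each minimal hypersurface with finite total curvature and index $I$. The flows in \cite{CHL} have finite total curvature and finite mass drop. Huang \cite{Hu} characterized them among the flows that converge to the minimal hypersurface with integrable distance, and Mramor \cite{M} studied the eternal mean convex case in $\R^3$. This raises two questions. Does every ancient flow with finite total curvature and finite mass drop come out of a minimal hypersurface? If not, what are the other flows? For $n\ge3$ we answer the first question in the negative, and we find the asymptotics of all such flows with entropy less than three. In this range the only static examples are the hyperplane and, by Schoen's theorem \cite{S}, the catenoid.

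\bigskip

For $n\ge3$, the catenoid $\Si$ with waist radius one lies in the slab $\R^n\times(-h,h)$, where
\[
h=\int_1^\infty(s^{2n-2}-1)^{-1/2}ds .
\]
Given widely separated points $p=(p_1,\dots,p_N)$ in $\R^n$, let $\Si_p$ be the pair of hyperplanes $\R^n\times\{\pm h\}$ joined by a copy of $\Si$ at each $p_j$; see Section \ref{sec:necks}. A \emph{central configuration} is an $N$-tuple $\xi$ of distinct points of $\R^n$ with
\begin{equation}\label{eq:cc}
\xi_j=\sum_{k\ne j}\frac{\xi_j-\xi_k}{|\xi_j-\xi_k|^n},\qquad j=1,\dots,N .
\end{equation}
Central configurations exist for every $N$. For $n=3$ they are the equal mass central configurations of celestial mechanics, with a fixed normalization. The main results are as follows.

\begin{theorem}\label{thm:exist}
Let $n\ge3$, $N\ge2$, and let $\xi^*$ be a central configuration. There are $t_*<0$, $\e>0$, and pairwise distinct ancient flows $M^{\bfa}_t\subset\R^{n+1}$, $t\le t_*$, indexed by $\bfa\in B_\e(0)\subset\R^N$, with finite total curvature, finite mass drop, and entropy two. Each $M^\bfa_t$ is the normal graph over some $\Si_{p(t)}$ of a function $\vp(t)$ which tends to zero in every $C^k$ as $t\to-\infty$, and
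\begin{equation}\label{eq:asymp}
\lim_{t\to-\infty}\Big(\frac{h}{n^2|t|}\Big)^{1/n}p(t)=\xi^*,\qquad
\|\nabla\vp(t)\|_{L^2}^2+\int_{-\infty}^t\int H^2\le C|t|^{\frac2n-1}.
\end{equation}
Moreover, the total curvature tends to $N\int_\Si|A|^n$.
\end{theorem}

No symmetry or nondegeneracy of $\xi^*$ is required. The converse assumes no symmetry, no pointwise curvature bound, and no backward limit.

\begin{theorem}\label{thm:class}
Let $M_t\subset\R^{n+1}$, $n\ge3$, be an ancient flow with finite total curvature and entropy less than three, other than a static hyperplane. Then $M_t$ has finite mass drop if and only if each of its tangent flows at $-\infty$ is a multiple of a hyperplane. In this case, after a rigid motion and a parabolic rescaling, the flow lies in $\R^n\times[-h,h]$, and one of the following holds for sufficiently negative $t$.
\begin{enumerate}
\item $M_t$ is the static catenoid $\Si$, or a time translate of one of the two mean convex flows out of $\Si$ constructed in \cite{CHL}.
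\item For some $N\ge2$ and some central configuration $\xi^*$, the flow has all the asymptotic properties stated in Theorem \ref{thm:exist}.
\end{enumerate}
\end{theorem}

The two-dimensional catenoid does not lie in a slab, and the size of the necks becomes a further unknown. Flows with several necks still exist.

\begin{theorem}\label{thm:R3}
For every $g\ge1$ there is an ancient flow $M_t\subset\R^3$ of genus $g$, with two ends and entropy two, such that $\int_{M_t}|A|^2\to8\pi(g+1)$ as $t\to-\infty$. It has $g+1$ necks which, rescaled by $a(t)^{-1}$, converge to the unit catenoid. They lie at the vertices of a regular polygon of circumradius $\ell(t)$, and
\[
\ell(t)=(2+o(1))\sqrt{g|t|/\log|t|},\qquad a(t)=(\log|t|)^{g+o(1)}.
\]
\end{theorem}

Theorem \ref{thm:class} classifies the asymptotics. For $N\ge2$ we do not prove that the flows $M^\bfa_t$ are the only ones with limit $\xi^*$, and for $n=2$ we prove existence only.

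\bigskip

The mechanism behind the first two theorems is that the necks attract each other according to the law
\[
\frac{dp_j}{dt}\approx-\frac nh\sum_{k\ne j}\frac{p_j-p_k}{|p_j-p_k|^n}.
\]
Such forces are the balancing conditions in Traizet's constructions of minimal surfaces \cite{T}. We derive the law from the first moment of the area measure and the stress tensor, a method used for Ginzburg--Landau vortices in \cite{JS,BOS}. Coercivity of the energy near a bubble is used much as for the critical heat equation \cite{CMR,KM}; see also the ancient Yamabe flows of \cite{DPS}. Topological selection of unstable directions appears for instance in \cite{CMM} and, for an immortal flow with one catenoidal neck, in \cite{CS}. The main difficulty in Theorem \ref{thm:class} is that closeness to a double hyperplane gives no pointwise regularity. We work instead with the vertical thickness of the enclosed region, which solves the heat equation up to an error controlled by the total curvature.

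Section \ref{sec:prel} collects facts about the catenoid and defines hypersurfaces with $N$ necks. Section \ref{sec:est} contains the energy estimates and the law of motion. Theorem \ref{thm:exist} is proved in Section \ref{sec:exist}, Theorem \ref{thm:class} in Section \ref{sec:class}, and Theorem \ref{thm:R3} in Section \ref{sec:R3}.

\section{Preliminaries}\label{sec:prel}
Until Section \ref{sec:R3} we assume $n\ge3$. We write $x=(y,z)\in\R^n\times\R$. The symbols $\nabla$ and $D$ denote tangential and Euclidean derivatives, $H=\dv\nu$, and $\nu_z$ is the vertical component of $\nu$. Thus $|\nabla z|^2=1-\nu_z^2$ and $|\nabla\nu_z|\le|A||\nabla z|$.

\subsection{The catenoid}
Let $\bar u(r)=\int_r^\infty(s^{2n-2}-1)^{-1/2}ds$, so that $\Si=\{|z|=h-\bar u(|y|),\ |y|\ge1\}$. Its \emph{waist} is $S=\Si\cap\{z=0\}$, and we put $\sigma=|S|$. The normal points out of the region between the two sheets, and its horizontal part is $-y/|y|^n$. The divergence theorem for the position vector gives
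\[
\cE_0:=\lim_{R\to\infty}\big(|\Si\cap\{|y|<R\}|-2|B_R|\big)=2\sigma h/n .
\]

\begin{theorem}[\cite{S,Ty}]\label{thm:schoen}
A complete connected embedded minimal hypersurface in $\R^{n+1}$, $n\ge3$, with finite total curvature has finitely many ends. Each end is a graph of height $O(|y|^{2-n})$ over a hyperplane. If there is one end, the hypersurface is a hyperplane. If there are two, it is a catenoid.
\end{theorem}

Let $\dot H^1=\{\vp\in L^{2n/(n-2)}:\nabla\vp\in L^2\}$ and $Q(\vp,\psi)=\int_\Si\nabla\vp\cdot\nabla\psi-|A|^2\vp\psi$. The Jacobi field $x\cdot\nu$ equals $-1$ on $S$ and tends to $h$ at both ends, so it has a compact nodal domain. Hence we can fix a rotationally symmetric $\psi\in C_c^\infty(\Si)$ with $Q(\psi,\psi)<0$. We extend it to a function in $C_c^\infty(\R^{n+1})$. The next lemma restates the known index and nullity of the catenoid.

\begin{lemma}\label{lem:cat}
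If $0\ne\vp\in\dot H^1(\Si)$, $Q(\vp,\psi)=0$ and $\int_S\vp\,y=0$, then $Q(\vp,\vp)>0$. Moreover, $Q$ has index one.
\end{lemma}

\begin{proof}
Expand in spherical harmonics. In degree one, the horizontal components of $\nu$ provide the positive radial solution $|y|^{1-n}$. So $Q\ge0$ in degree one, with equality only on these Jacobi fields, which the condition on $S$ excludes. It follows also that $Q>0$ in higher degrees.

The Jacobi field $\nu_z$ has a sign on each half of $\Si$, so $Q\ge0$ on radial functions vanishing on $S$. Thus $Q$ has index one on radial functions. Therefore $Q\ge0$ on the $Q$-orthogonal complement of $\psi$, and a null vector there is a radial Jacobi field. These are spanned by $\nu_z$ and $x\cdot\nu$, whose limits at the two ends are $(1,-1)$ and $(h,h)$. No nontrivial combination lies in $\dot H^1$.
\end{proof}

\subsection{Hypersurfaces with $N$ necks}\label{sec:necks}
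Fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac13,\infty)$. For $p\in(\R^n)^N$ put $d=\min_{j\ne k}|p_j-p_k|$ and $\rho(y)=\min_j|y-p_j|$, with $d=\infty$ if $N=1$. For large $d$ define
\[
\Si_p=\Big\{|z|=h-\sum_j\chi(|y-p_j|/d)\,\bar u(|y-p_j|),\ \rho\ge1\Big\}.
\]
On $\Si_p$ we have $|\nabla z|\le C\rho^{1-n}$, $|A|\le C\rho^{-n}$ and $|H|\le Cd^{-n}$, and all three vanish for $\rho\ge d/3$. Extending functions on each sheet across the holes gives, uniformly in $p$,
\begin{equation}\label{eq:hardy}
\|\vp\|_{L^{2n/(n-2)}}+\|\vp/\rho\|_{L^2}\le C\|\nabla\vp\|_{L^2},\qquad\vp\in\dot H^1(\Si_p).
\end{equation}

\begin{definition}\label{def:necks}
Let $\eta>0$ be small. A hypersurface $M$ \emph{has $N$ necks} if it is the normal graph of some $\vp\in\dot H^1(\Si_p)$ with $\|\vp\|_{C^2}<\eta$ and $d>1/\eta$, where $p_j$ is the barycenter of the disc enclosed by the $j$-th component of $M\cap\{z=0\}$.
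\end{definition}

The barycenter condition reads $\int_S(1-\vp(\cdot+p_j))^{n+1}y=0$. With the trace inequality it gives
\begin{equation}\label{eq:bary}
\Big|\int_S\vp(\cdot+p_j)\,y\Big|\le C\eta\|\nabla\vp\|_{L^2}.
\end{equation}
Over $\{\rho\ge2\}$ the two sheets of $M$ are graphs $\pm z=h-u_\pm(y)$. For $u=u_\pm$ we have $H=\dv(Du/W)$, where $W=\sqrt{1+|Du|^2}$.

\subsection{Notations}
Let $\pi(y,z)=y$, and let $\fe=\pi_\#\mu-2\,dy$ be the excess of the projected area measure over two sheets. An unlabeled norm is the $L^2$ norm. For a hypersurface with $N$ necks we set
\[
\cD=N\cE_0-\fe(\R^n),\qquad X=\int_MH^2,\qquad b_j=\int_MH\psi_j,\qquad\psi_j=\psi(\cdot-p_j).
\]
We also put $\beta=1-\frac2n$, $\lambda(t)=(n^2|t|/h)^{1/n}$, and
\[
U(p)=\frac1{n-2}\sum_{j<k}|p_j-p_k|^{2-n},\qquad\Phi(\xi)=\tfrac12|\xi|^2+U(\xi).
\]
Equation \eqref{eq:cc} says $D\Phi(\xi)=0$. Along a flow, every test function $\zeta(y)$ satisfies
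\begin{equation}\label{eq:area}
\frac d{dt}\int\zeta\,d\mu+\int\zeta H^2d\mu=-\int H\nu\cdot D\zeta\,d\mu=-\int\big(\Delta\zeta-D^2\zeta(\nu,\nu)\big)d\mu .
\end{equation}

Let $P_r=\{|x|<r,\ -r^2<t\le0\}$. We use the following facts about flows of finite entropy \cite{E,I,W}. Area ratios are bounded. Sequences with bounded entropy subconverge to integral Brakke flows. Limits of points on the flows lie in the support of the limit, and the convergence is smooth wherever the limit is smooth with multiplicity one. Tangent flows at $-\infty$ are self-similar, and their Gaussian density equals the entropy. A nonnegative subsolution of the heat equation on the flow is bounded in $P_1$ by a multiple of its $L^2$ norm in $P_2$.

From complete initial data of bounded geometry, the flow exists for a definite time, is unique among flows of bounded curvature, and depends continuously on the data. Curvature bounds then give bounds on all derivatives \cite{EH,CY}. By \emph{interpolation} we mean that, on a unit ball, bounds on all derivatives of $f$ imply $\|f\|_{C^k}\le C\|f\|^\gamma$ for each $k$ and each $\gamma<1$.

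\section{Energy and motion of the necks}\label{sec:est}
In this section $\eta$ is sufficiently small, and constants depend only on $n$ and $N$ unless stated otherwise.

\subsection{Energy estimates}
\begin{lemma}\label{lem:energy}
If $M$ has $N$ necks, then
\begin{equation}\label{eq:coer}
\cD+c\|\nabla\vp\|^2\le C|b|^2+Cd^{2-n},\qquad|\cD|\le C\|\nabla\vp\|^2+Cd^{2-n}.
\end{equation}
If $\vp=\sum\alpha_j\psi_j$, then
\begin{equation}\label{eq:init}
b_j=Q(\psi,\psi)\alpha_j+O(\eta|\alpha_j|),\qquad\cD\ge c|\alpha|^2-Cd^{2-n}.
\end{equation}
If $N\ge2$, $\|\nabla\vp\|\le1$, $|\zeta|\le d$ and $|D\zeta|\le1$, then
\begin{equation}\label{eq:moment}
\Big|\int\zeta\,d\fe-\cE_0\sum_j\zeta(p_j)\Big|\le Cd\big(\|\nabla\vp\|+d^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
In terms of the curvatures of $\Si_p$, the area element of the graph is
\[
J=1+H\vp+\tfrac12\big(|\nabla\vp|^2+(H^2-|A|^2)\vp^2\big)+O(\eta)\big(|\nabla\vp|^2+|A|^2\vp^2\big).
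\]
The total excess of $\Si_p$ is $N\cE_0+O(d^{2-n})$, and $\int|H\vp|\le Cd^{1-n/2}\|\nabla\vp\|$ by \eqref{eq:hardy}. With $Q_p(\vp)=\int_{\Si_p}|\nabla\vp|^2-|A|^2\vp^2$ we obtain
\[
-\cD=\tfrac12Q_p(\vp)+O\big(\eta\|\nabla\vp\|^2+d^{1-n/2}\|\nabla\vp\|+d^{2-n}\big).
\]
Since the mean curvature operator is quasilinear, $b_j=Q(\vp,\psi_j)+O(\eta\|\vp\|_{H^1(\operatorname{spt}\psi_j)})$. This proves \eqref{eq:init} and the second part of \eqref{eq:coer}. In view of \eqref{eq:bary}, the first part follows from
\[
Q_p(\vp)\ge c\|\nabla\vp\|^2-C\sum_j\Big(Q(\vp,\psi_j)^2+\Big|\int_S\vp(\cdot+p_j)y\Big|^2\Big)\qquad\text{for large }d.
\]
If this inequality fails, there are $\vp_i$ with $\|\nabla\vp_i\|=1$ and $d_i\to\infty$ for which $\limsup Q_p(\vp_i)\le0$ and the last sum tends to zero. Let $\vp^j\in\dot H^1(\Si)$ be the weak limits at the necks. Then $\sum\|\nabla\vp^j\|^2\le1$. The potential term converges, by \eqref{eq:hardy} and the decay of $|A|$. Hence
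\[
\Big(1-\sum_j\|\nabla\vp^j\|^2\Big)+\sum_jQ(\vp^j,\vp^j)\le0 .
\]
Lemma \ref{lem:cat} forces every $\vp^j$ to vanish, and then $1\le0$, a contradiction.

For $M=\Si_p$, the left side of \eqref{eq:moment} is at most $C\log d$, because the density of $\fe$ is $O(\rho^{2-2n})$ for $\rho\ge2$. Passing to the graph changes it by at most
\[
d\int|J-1|+C\int|\vp||\nabla z|\le Cd\|\nabla\vp\|.\qedhere
\]
\end{proof}

\subsection{The force on a neck}
\begin{lemma}\label{lem:force}
Let $M$ have $N\ge2$ necks, with $\|\nabla\vp\|\le1$. Let
\[
\zeta(y)=e\cdot(y-q)\,\chi(|y-q|/d_0),
\]
where $|e|=1$, $|q-p_j|\le d_0/100$ and $|d-d_0|\le d_0/50$. Then the right side of \eqref{eq:area} equals
\[
2\sigma\,e\cdot D_{p_j}U+O\big(d^{1-n}\|\nabla\vp\|+d^{-n}+d^{1-n/2}X^{1/2}+dX\big).
\]
\end{lemma}

\begin{proof}
Let $u=u_\pm$, so that $\|Du\|\le C$. Let $\vartheta$ be a function of $\rho$ which vanishes for $\rho\le2$ and equals one for $\rho\ge3$. Then
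\[
\Delta(\vartheta u)=f+\dv F+\vartheta H,\qquad f=\frac{D\vartheta\cdot Du}W,\qquad F=uD\vartheta+\vartheta\Big(1-\frac1W\Big)Du .
\]
Here $\|F\|_{L^1}+\|F\|\le C$. The function $f$ is bounded and supported in $\{\rho\le3\}$, and its integral around each neck is $-\sigma+O(\|\nabla\vp\|)$. Let $\Gamma$ be the fundamental solution of $-\Delta$. By Liouville's theorem,
\[
\vartheta u=-\Gamma*f-\dv(\Gamma*F)+v_1,\qquad Dv_1=-D\Gamma*(\vartheta H),
\]
and $\|Dv_1\|_{L^{2n/(n-2)}}\le CX^{1/2}$ by the Hardy--Littlewood--Sobolev inequality.

Put $u_0=\sigma\sum_k\Gamma(\cdot-p_k)$ and $v=u-u_0$. Let $B$ be a ball of radius $d/20$ in $\{\rho\ge d/10\}$. Estimating the three terms separately gives
\[
\inf_{c\in\R}\|v-c\|_{L^1(B)}\le C\big(d^2\|\nabla\vp\|+d+d^{2+n/2}X^{1/2}\big).
\]
In $B$ we have $\dv(W^{-1}Dv)=H+\dv((1-W^{-1})Du_0)$, and the last vector field has norm at most $Cd^{1-n}$. The Caccioppoli inequality, with the $L^1$ norm on the right, now gives on the annulus $\mathcal A=\{d_0/4\le|y-q|\le d_0/3\}$
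\begin{equation}\label{eq:Dv}
\|Dv\|_{L^2(\mathcal A)}\le C\big(d^{1-n/2}\|\nabla\vp\|+d^{-n/2}+dX^{1/2}\big).
\end{equation}

The Hessian $D^2\zeta$ is supported in $\mathcal A$ and is $O(1/d)$. Let $\mathsf S(u)=Du\otimes Du-\frac12|Du|^2I$. Since $\int\Delta\zeta\,dy=0$, each sheet contributes
\[
\int\mathsf S(u):D^2\zeta\,dy+O\Big(d^{-1}\int_{\mathcal A}|Du|^4\Big)
\]
to the right side of \eqref{eq:area}. By \eqref{eq:Dv} and $|Du_0|\le Cd^{1-n}$, this equals $\int\mathsf S(u_0):D^2\zeta$ up to the stated error. The tensor $\mathsf S(u_0)$ is divergence free away from the poles. Near $p_j$, with $\omega=(y-p_j)/|y-p_j|$, we have $Du_0=-|y-p_j|^{1-n}\omega+D_{p_j}U+o(1)$. Therefore
\[
\int\mathsf S(u_0):D^2\zeta=-\lim_{r\to0}\int_{\partial B_r(p_j)}\mathsf S(u_0)(e,\omega)=\sigma\,e\cdot D_{p_j}U.\qedhere
\]
\end{proof}

\subsection{The law of motion}
Consider a flow whose slices have $N$ necks, with $\|\nabla\vp\|$ locally bounded in time. The slices meet $\{z=0\}$ transversally, so $|p'|\le C\sup|H|\le C$. We have
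\begin{equation}\label{eq:Db}
\cD'=X,\qquad|b|^2\le CX,\qquad\big|(|b|^2)'\big|\le CX .
\end{equation}
The first identity follows from \eqref{eq:area} as $\zeta\to1$. For the last inequality, use $\partial_tH=\Delta H+|A|^2H$ and move the Laplacian onto $\psi_j$ to get $|b'|\le CX^{1/2}$.

\begin{proposition}\label{prop:motion}
There is $c_0>0$ with the following property. Let a flow have $N\ge2$ necks on a time interval $I\ni t_0$, and put $d_0=d(t_0)$. Suppose that $|I|\le c_0d_0^n$ and
\[
\delta:=\sup_I\|\nabla\vp\|+\Big(\int_IX\Big)^{1/2}+d_0^{-1/2}\le c_0 .
\]
Then for $t\in I$ we have $|p(t)-p(t_0)|\le d_0/100$ and
\[
\Big|p(t)-p(t_0)-\frac nh\int_{t_0}^tDU(p)\Big|\le C\delta d_0 .
\]
\end{proposition}

\begin{proof}
As long as $|p-p(t_0)|\le d_0/100$, integrate \eqref{eq:area} with the function $\zeta$ of Lemma \ref{lem:force} and $q=p_j(t_0)$. By \eqref{eq:moment}, the increment of $\int\zeta\,d\mu$ is $\cE_0\,e\cdot(p_j(t)-p_j(t_0))+O(\delta d_0)$. The term $\iint\zeta H^2$ and the time integral of the error in Lemma \ref{lem:force} are $O(\delta d_0)$. Since $2\sigma/\cE_0=n/h$, the second inequality follows. It gives $|p(t)-p(t_0)|\le Cc_0d_0$, so the first inequality persists if $c_0$ is small.
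\end{proof}

Introduce $\xi=p/\lambda(t)$ and $s=-\frac1n\log|t|$. The equation $p'=\frac nhDU(p)$ becomes $d\xi/ds=D\Phi(\xi)$.

\begin{corollary}\label{cor:ode}
Suppose that, on an interval $I$ of sufficiently negative times, $\xi$ stays in a fixed compact set of configurations of distinct points, and
\begin{equation}\label{eq:rate}
\|\nabla\vp(t)\|^2+\int_{I\cap(-\infty,t]}X\le C_0|t|^{-\beta}.
\end{equation}
Then there is a curve $\tilde\xi$ with $d\tilde\xi/ds=D\Phi(\xi)$ and $|\tilde\xi-\xi|\le Ce^{s/2}$, where $C$ depends on $C_0$ and the compact set. If $I$ has a first point, then $\tilde\xi=\xi$ there.
\end{corollary}

\begin{proof}
Proposition \ref{prop:motion} applies on $s$-intervals of a fixed length, with $\delta\le C|t|^{-1/2n}=Ce^{s/2}$. So $\xi-\int D\Phi(\xi)\,ds$ oscillates by $O(e^{s/2})$ on each of them. Sum these oscillations from the left.
\end{proof}

\section{Existence of ancient solutions}\label{sec:exist}
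\subsection{Solutions on finite time intervals}
Fix $\xi^*$, and let $\Pi$ be the projection onto the span $E_+$ of the eigenvectors of $B=D^2\Phi(\xi^*)$ with positive eigenvalue. Fix $\gamma\in(0,\frac12)$ smaller than all these eigenvalues. We choose first $\eta$ small and then $t_*$ very negative, both depending on $\xi^*$.

Let $-T<t_*-1$, $\alpha\in\R^N$ and $w\in E_+$. At time $-T$ start the flow from the normal graph of $\sum\alpha_j\psi_j$ over $\Si_p$, where $p=\lambda(-T)(\xi^*+w)$. This hypersurface is flat outside a compact set. By the maximum principle, $\vp$ then decays exponentially in space on bounded time intervals. Call the flow \emph{admissible} on $[-T,t_1]$ if it has $N$ necks and $|\xi-\xi^*|<\eta$ throughout this interval.

\begin{proposition}\label{prop:apriori}
Let the flow be admissible on $[-T,t_1]$, where $t_1\le t_*$. Suppose that $|b(t_1)|^2\le|t_1|^{-\beta}$ and $\Pi(\xi(t_1)-\xi^*)=0$. Then \eqref{eq:rate} holds on $[-T,t_1]$, and
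\[
\|\vp\|_{C^2}\le\eta/2,\qquad|\xi-\xi^*|\le Ce^{\gamma s}\le\eta/2 .
\]
The constants do not depend on $T$, $t_1$ or $t_*$.
\end{proposition}

\begin{proof}
Admissibility gives $d\asymp|t|^{1/n}$. By \eqref{eq:coer} and \eqref{eq:Db} we have $\cD\le C\cD'+C|t|^{-\beta}$ and $\cD(t_1)\le C|t_1|^{-\beta}$. Hence
\begin{equation}\label{eq:gron}
\cD(t)\le e^{(t-t_1)/C}\cD(t_1)+\int_t^{t_1}e^{(t-\tau)/C}|\tau|^{-\beta}d\tau\le C|t|^{-\beta}.
\end{equation}
On the other hand $\cD(t)\ge\cD(-T)\ge c|\alpha|^2-CT^{-\beta}$ by \eqref{eq:init}. Thus $|\alpha|^2+\int_{-T}^tX\le C|t|^{-\beta}$. Now \eqref{eq:Db} gives $|b|^2\le C|t|^{-\beta}$, and \eqref{eq:coer} gives \eqref{eq:rate}. By \eqref{eq:hardy} and interpolation, $\|\vp\|_{C^k}\le C_k|t|^{-\beta/4}$.

By Corollary \ref{cor:ode}, the curve $\omega=\tilde\xi-\xi^*$ satisfies
\[
\frac{d\omega}{ds}=B\omega+O(\eta|\omega|+e^{s/2}).
\]
Moreover $(1-\Pi)\omega=0$ at the initial time, and $|\Pi\omega|\le Ce^{s/2}$ at the final time. Integrate $(1-\Pi)\omega$ forward and $\Pi\omega$ backward. As $B$ has no eigenvalue in $(0,\gamma]$, the number $m=\sup e^{-\gamma s}|\omega|$ satisfies $m\le C(\eta m+1)$. So $m\le C$ for small $\eta$.
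\end{proof}

\subsection{Ancient solutions}
\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $|\bfa|^2<|t_*-1|^{-\beta}$. Let $\mathcal O$ be the set of $(\alpha,w,t)$ with $t\in[-T,t_*]$ for which the flow is admissible on $[-T,t]$. It is bounded and relatively open. On $\mathcal O$ define the continuous map
\[
\Psi_t(\alpha,w)=\big(b(t)-(1+t-t_*)_+\,\bfa,\ \Pi(\xi(t)-\xi^*)\big)\in\R^N\times E_+ .
\]
Proposition \ref{prop:apriori} applies at every zero of $\Psi$. Its conclusions pass to limits of zeros and imply admissibility, so the zero set is a compact subset of $\mathcal O$. By homotopy invariance, the Brouwer degree of $\Psi_t$ at $0$ on the $t$-slice of $\mathcal O$ is independent of $t$. At $t=-T$ it is $(-1)^N$, by \eqref{eq:init}. Hence $\Psi_{t_*}$ has a zero.

Let $T\to\infty$. A subsequence of these flows converges smoothly to an ancient flow with $N$ necks which satisfies \eqref{eq:asymp}, $\|\vp\|_{C^k}\to0$, and $b(t_*)=\bfa$. In particular, different $\bfa$ give different flows. The height, the area ratios and the total variation of $\fe$ are bounded. So the tangent flow at $-\infty$ is a double hyperplane, and the entropy is two.

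By interpolation, $\sup_{B}|D^2u_\pm|^n\le C\int_B|Du_\pm|^2$ on unit balls $B\subset\{\rho\ge3\}$. Summing gives
\begin{equation}\label{eq:tc}
\int_{M_t\cap\{\rho\ge R\}}|A|^n\le CR^{2-n}+C\|\nabla\vp\|^2,\qquad R\ge5 .
\end{equation}
Therefore the total curvature is bounded and tends to $N\int_\Si|A|^n$.
\end{proof}

\section{Space-time asymptotics and classification}\label{sec:class}
In this section $M_t$, $t\le0$, has finite total curvature and entropy less than three, and is not a static hyperplane. Constants may depend on the flow.

\subsection{The tangent flow at $-\infty$}
The first part of the next proof uses the idea of curvature varifolds \cite{Hut}.

\begin{lemma}\label{lem:blowdown}
If the mass drop is finite, then every tangent flow at $-\infty$ is a multiple of a hyperplane.
\end{lemma}

\begin{proof}
The mass drop of the rescaled flows tends to zero. So the tangent flow is static, and it is a stationary integral cone $V$ of density less than three. Let $M_i$ be the rescaled slices at time $-1$. The measures $|A|^n\mu$ subconverge to a finite measure, which has small mass in small punctured balls about the origin. After magnifying $M_i$ by factors tending slowly to infinity, we may therefore assume that $\int|A|^n\to0$ on compact subsets of $\R^{n+1}\setminus\{0\}$. We still have $M_i\to V$, smoothly near points of density one. By H\"older's inequality, $\int_{M_i\cap B_R}|A|\to0$ for all $R$.

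For any even $C^1$ function $g$ and compactly supported vector field $Y$, it follows that $\int g(\nu)\dv_{M_i}Y\to0$. So the part of $V$ whose normal line lies in a given Borel set is itself a stationary integral cone. Each nonzero part has density at least one, and thus at most two normal lines occur. By the constancy theorem, $V$ is a multiple of a hyperplane or the sum of two distinct hyperplanes $\Pi_1,\Pi_2$.

In the second case, consider unit two-dimensional discs orthogonal to $\Pi_1\cap\Pi_2$ and centered in its unit ball. Almost every such disc meets $M_i$ in embedded curves with four endpoints, which lie near $\Pi_1,\Pi_2,\Pi_1,\Pi_2$ in cyclic order. The curves do not cross, so one of them runs from $\Pi_1$ to $\Pi_2$, and $\int|A|\ge c$ along it. By the coarea formula this contradicts $\int_{M_i\cap B_2}|A|\to0$.
\end{proof}

From now on we assume only that every tangent flow at $-\infty$ is a multiple of a hyperplane. Entropy one would make the flow a hyperplane, so the multiplicity and the entropy are two.

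\subsection{The thickness and the height}
For a function $G$ on $M_t$, let $[G](y)$ be the sum of its values on the fiber over $y$. Thus $\int[G]\zeta\,dy=\int G\zeta|\nu_z|\,d\mu$, and $[1]$ counts the points of the fiber. The tangent fields $\nu_ze_i-\nu_ie_z$ are divergence free on $M_t$. Integrating by parts against them gives, for open $B\subset\R^n$,
\begin{equation}\label{eq:BV}
\big|D[G\operatorname{sgn}\nu_z]\big|(B)\le C\int_{\pi^{-1}B}|\nabla G|\,d\mu .
\end{equation}
Since $z$ solves the heat equation on the flow, for $\zeta\ge0$ we have
\begin{equation}\label{eq:cacc}
\frac d{dt}\int z^2\zeta\,d\mu\le-\int\zeta|\nabla z|^2d\mu+C\int z^2\Big(\frac{|D\zeta|^2}\zeta+|D^2\zeta|\Big)d\mu .
\end{equation}

Suppose that the flow lies between two graphs and that generic fibers have an even number of points. Then it bounds a region $\Omega_t$ between these graphs. Take $\nu$ to point out of $\Omega_t$. The \emph{thickness} $\theta=[z\operatorname{sgn}\nu_z]$ is the length of the fiber of $\Omega_t$. We have $\frac d{dt}\int\theta\zeta\,dy=-\int H\zeta\,d\mu$ and $\int\theta\Delta\zeta\,dy=\int\nu\cdot D\zeta\,d\mu$. The first variation formula for $\zeta\nu_ze_z$ reads
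\[
\int H\zeta\nu_z^2\,d\mu=\int\big(\zeta A(\nabla z,\nabla z)-\nu_z^2\,\nu\cdot D\zeta\big)d\mu .
\]
Combining the three identities, we obtain
\begin{equation}\label{eq:thick}
\Big|\frac d{dt}\int\theta\zeta\,dy-\int\theta\Delta\zeta\,dy\Big|\le C\int\big(|\zeta||A|+|D\zeta|\big)|\nabla z|^2d\mu .
\end{equation}
By finite total curvature, $\int|A||\nabla z|^2\le C(\int|\nabla z|^2)^{1-1/n}$ on any subset of $M_t$. For $n\ge3$ this is of smaller order than the height, which leads to the following linearization.

\begin{lemma}\label{lem:lin}
Let $r_i\to\infty$, and let $M^i_t$ be obtained from $r_i^{-1}M_{r_i^2t}$ by rigid motions whose translation parts tend to zero. Suppose that $\e_i\to0$ and that $|z|\le C\e_iK^{3/2}$ on $M^i\cap P_K$ for all $K\ge1$. Along a subsequence there are an affine function $l(y)$ and a number $a\ge0$ such that the following hold for each $K$.
\begin{enumerate}
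\item Outside a subset of $B_K\times(-K^2,0)$ of measure $o(1)$, the fiber in $\{|z|<1\}$ consists of two points $z_-<z_+$, and $z_\pm/\e_i\to l\pm a$ in measure.
\item $\limsup_i\sup_{M^i\cap P_K}|z/\e_i-l|\le a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in $\{|z|<1\}$ over compact subsets of $\R^n\times(-\infty,0)$. The flows converge to $\{z=0\}$ with multiplicity two, so $\iint H^2\to0$ by \eqref{eq:area}. By \eqref{eq:cacc}, $\iint|\nabla z|^2\le C\e_i^2$.

The functions $[|\nu_z|]$ converge weakly to $2$ at almost every time. By \eqref{eq:BV}, their spatial variation tends to zero in $L^1(dt)$. So they converge to $2$ in $L^1$. Since $\int([1]-[|\nu_z|])\,dy\le\int|\nabla z|^2d\mu$, the same is true of $[1]$. Thus most fibers have two points, and the thickness $\theta_i$ is defined.

Let $\kappa_i=[z|\nu_z|]$. By \eqref{eq:BV}, both $\theta_i/\e_i$ and $\kappa_i/\e_i$ are bounded in $L^1(dt;BV)$. The time integral of the error in \eqref{eq:thick} is $O(\e_i^{2-2/n})=o(\e_i)$. Also, $\int\kappa_i\zeta\,dy$ differs from $\int z\zeta\,d\mu$ by $o(\e_i)$ in $L^1(dt)$, and
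\[
\frac d{dt}\int z\zeta\,d\mu=\int z\big(\Delta\zeta-D^2\zeta(\nu,\nu)-2H\nu\cdot D\zeta-H^2\zeta\big)d\mu ,
\]
where the last three terms are $o(\e_i)$ in $L^1(dt)$. Hence the spatial mollifications of $\theta_i/\e_i$ and $\kappa_i/\e_i$ are precompact in $L^1$. By the $BV$ bound, so are the functions themselves.

The limits solve the heat equation and are $O(K^{3/2})$ on $B_K\times(-K^2,0)$, so they are affine functions of $y$. The first is nonnegative, hence a constant $2a$. Call the second $2l$. This proves (1). The function $(|z/\e_i-l|-a)_+$ is convex in $x$, so it is a subsolution on the flow. By (1) it tends to zero in $L^2(d\mu\,dt)$ on each $P_K$, and (2) follows.
\end{proof}

Let $w_r=\exp(-\sqrt{1+|y|^2/r^2})$, and put
\[
Y_r(t)=\int w_r|\nabla z|^2d\mu,\qquad\cT(r)=1+\frac1{r^2}\int_{-r^2}^0Y_r\,dt,\qquad\bar\theta_r(t)=\frac{\int\theta w_r\,dy}{\int w_r\,dy}.
\]

\begin{proposition}\label{prop:slab}
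After a rigid motion and a parabolic rescaling, $|z|\le h$ on the flow, and for $r\ge1$ and $-r^2\le t\le0$
\begin{equation}\label{eq:mean}
0\le2h-\bar\theta_r(t)\le C\sum_{k\ge0}(2^kr)^{2-n}\cT(2^kr)^{1-1/n}.
\end{equation}
Moreover $\cT(r)\le Cr^{n-7/4}$, so the right side of \eqref{eq:mean} is $O(r^{-1/6})$.
\end{proposition}

\begin{proof}
\emph{Step 1: slow growth.} Let $\omega(r)$ be the least half-width of a slab containing the part of the flow in $P_r$. By assumption $\omega(r)=o(r)$. The slice $M_{-r^2/2}\cap B_r$ is within Hausdorff distance $o(r)$ of a disc. Hence, for large $r$, the signed distances to the middle planes of optimal slabs at scales $r$ and $2r$ differ by at most
\begin{equation}\label{eq:planes}
C\omega(2r)(1+|x|/r).
\end{equation}

We claim that $\omega(r)\le Cr^{1/8}$. Otherwise take $R_i\to\infty$ with $\omega(R_i)R_i^{-1/8}\to\infty$. Choose $r_i\ge1$ at which $\omega(r)/\max\{(r/R_i)^{1/8},r/R_i\}$ is at least half of its supremum over $r\ge1$. Then $r_i\to\infty$, and
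\[
\omega(Kr_i)\le2K\omega(r_i)\quad(K\ge1),\qquad\omega(r_i/K)\le2K^{-1/8}\omega(r_i)\quad(1\le K\le r_i).
\]
Move the middle plane at scale $r_i$ to $\{z=0\}$. By \eqref{eq:planes}, Lemma \ref{lem:lin} applies with $\e_i=\omega(r_i)/r_i$. Part (2) and the definition of $\omega(r_i)$ give $a\ge1$. The optimal slab at scale $r_i/K$ is nearly horizontal, so part (1) gives $a\le3K^{-1/8}$ for every $K$. This contradiction proves the claim.

By \eqref{eq:planes} the normals of the middle planes converge. After a rotation, $|z|\le Cr^{1/8}$ on the flow in $P_r$ for $r\ge1$. Then \eqref{eq:cacc} gives $\cT(r)\le Cr^{n-7/4}$.

\emph{Step 2: the height is comparable to the thickness.} Let $\omega_0(r)$ be half the oscillation of $z$ on the flow in $P_r$. It is nondecreasing, eventually positive, and $o(r^{1/2})$. So there are $r_i\to\infty$ with $\omega_0(Kr_i)\le2K^{1/2}\omega_0(r_i)$ for all $K\ge1$. Apply Lemma \ref{lem:lin} after vertical translations, with $\e_i=\omega_0(r_i)/r_i$. The function $l$ grows sublinearly, so it is constant, and then (1) and (2) give $a=1$. In particular generic fibers have an even number of points, so $\theta$ is defined globally. By dominated convergence,
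\begin{equation}\label{eq:thetaosc}
\bar\theta_{r_i}(t_i)=(2+o(1))\,\omega_0(r_i)\qquad\text{for some }t_i\in[-r_i^2,0].
\end{equation}

\emph{Step 3: the mean thickness converges.} Fix $r\ge1$ and $t\in[-r^2,0]$. For $\tau\le t$ let $G=e^{(t-\tau)\Delta}w_r/\int w_r$. If $R=2^kr$, where $k\ge0$ is the least integer with $|\tau|\le R^2$, then $G+R|DG|\le CR^{-n}w_R$. By \eqref{eq:thick} and $Y_R\le CR^n$,
\begin{equation}\label{eq:kernel}
\Big|\frac d{d\tau}\int\theta G\,dy\Big|\le CR^{-n}Y_R(\tau)^{1-1/n}.
\end{equation}
The integral of this over $\tau\le t$ is bounded by the right side of \eqref{eq:mean}. So $\int\theta G$ has a limit $2h_0$ as $\tau\to-\infty$. The limit does not depend on $r$, $t$, or the center of $w_r$. Indeed, two such kernels differ by $O(R^{-n-1}w_R)$, while $\int\theta w_R\le CR^{n+1/8}$. By \eqref{eq:thetaosc}, $\omega_0(r_i)\to h_0$. Hence $h_0>0$, and the flow lies in a horizontal slab of half-width $h_0$. Rescale so that $h_0=h$.
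\end{proof}

\subsection{Finite energy and finite mass drop}
\begin{proposition}\label{prop:finite}
The mass drop is finite, and $\sup_t\int_{M_t}|\nabla z|^2<\infty$. For all $t\le0$ and all balls $B\subset\R^n$ of radius $r\ge1$,
\begin{equation}\label{eq:morrey}
\frac1{|B|}\int_B(2h-\theta)\,dy\le Cr^{2-n}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: two sheets outside a set of bounded measure.} Integrate the divergence of $\zeta^{2n}z|\nabla z|^{2n-2}\nabla z$ over $M_t$. Using $|z|\le h$, $|\nabla^2z|\le|A|$ and Young's inequality, and letting $\zeta\to1$, we get
\[
\int|\nabla z|^{2n}\le C\int|A|^n\le C.
\]
So the steep set $\mathcal S=\{|\nu_z|<\frac12\}$ has bounded area.

Let $g$ be smooth, odd and nondecreasing, with $g=1$ on $[\frac12,1]$, and let $k=[|g(\nu_z)|]$. By \eqref{eq:BV}, $|Dk|(\R^n)\le C\int_{\mathcal S}|A|\le C$. The Sobolev inequality gives $\|k-m\|_{L^{n/(n-1)}}\le C$ for some constant $m$. Almost everywhere off $\pi(\mathcal S)$, the function $k=[1]$ is an even integer. So $m$ is an even integer, and $\int|[1]-m|\,dy\le C$. The entropy bound gives $m\le2$, and \eqref{eq:mean} excludes $m=0$.

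Thus $\int|[1]-2|\,dy\le C$. Apart from a subset of bounded area, $M_t$ consists of fibers with two points, neither of them steep. On such a fiber $[h-|z|]\le2h-\theta$. Consequently
\begin{gather}
\int w_r\,d\fe=\int w_r(1-|\nu_z|)\,d\mu+O(1),\label{eq:exc}\\
\int w_r(h^2-z^2)\,d\mu\le C+Cr^n(2h-\bar\theta_r).\label{eq:depth}
\end{gather}

\emph{Step 2: iteration.} By \eqref{eq:exc}, for a suitable $C_1$ the function $F=C_1+\int w_r\,d\fe$ is comparable to $1+Y_r$. By \eqref{eq:area}, $F'\le-\frac12\int w_rH^2+Cr^{-2}F$. Starting from a time in $[-4r^2,-r^2]$ at which $Y_r\le C\cT(2r)$, we find
\begin{equation}\label{eq:loc}
\sup_{[-r^2,0]}Y_r+\int_{-r^2}^0\int w_rH^2\le C\cT(2r).
\end{equation}
Since $(\partial_t-\Delta_{M_t})(h^2-z^2)=2|\nabla z|^2$, we also have
\[
\frac d{dt}\int w_r(h^2-z^2)\,d\mu\ge2Y_r-C\int w_r(h^2-z^2)(r^{-2}+H^2)\,d\mu .
\]
Integrate this over $[-r^2,0]$, and use \eqref{eq:mean}, \eqref{eq:depth} and \eqref{eq:loc}. As $\cT(2r)\le Cr^n$, the result is
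\[
\cT(r)\le C\sum_{k\ge0}2^{k(2-n)}\cT(2^kr)^{1-1/n},\qquad r\ge1 .
\]
So a bound $\cT\le Kr^\alpha$ with $0\le\alpha\le n-\frac74$ improves to $\cT\le CK^{1-1/n}r^{\alpha(1-1/n)}$, with $C$ independent of $K$ and $\alpha$. Iterating gives $\cT\le C^n$. The first two assertions follow from \eqref{eq:loc} as $r\to\infty$.

Now repeat Step 3 of Proposition \ref{prop:slab} with an arbitrary center and an arbitrary $t$. The right side of \eqref{eq:kernel} can be replaced by $C(r^2+t-\tau)^{-n/2}$, and \eqref{eq:morrey} follows.
\end{proof}

\subsection{Resolution into catenoids}
\begin{proposition}\label{prop:res}
There is $N\ge1$ such that $M_t$ has $N$ necks for all sufficiently negative $t$. As $t\to-\infty$, we have $d\to\infty$, $\|\nabla\vp\|\to0$, and $\|\vp\|_{C^k}\to0$ for every $k$.
\end{proposition}

\begin{proof}
\emph{Step 1: pointed limits.} Let $t_i\to-\infty$ and $y_i\in\R^n$. Since the mass drop is finite, the flows $M_{t_i+t}-y_i$ subconverge to a static flow. It is given by a stationary integral varifold $V$ in the slab, with density at most two at infinity. By \eqref{eq:morrey}, its support is not contained in a horizontal hyperplane. A point of density two would make $V$ a cone, and a cone in the slab is horizontal. So all densities are less than two.

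Near points of density one, $V$ is smooth and the convergence is smooth. Hence $|A|^n$ is integrable on the regular part of $V$, and the regular part of every iterated tangent cone is totally geodesic. Suppose that $V$ has a singular point. Dimension reduction \cite{Si} yields a nonplanar iterated tangent cone $C_0\times\R^{n-k}$, where the link of $C_0$ is a union of disjoint equators of $\mathbb S^k$ if $k\ge2$, and consists of three points if $k=1$. The first case is impossible, because any two equators meet. In the second case, a circle around the junction would meet some $M_t$ transversally in three points, which is also impossible.

So $V$ is a smooth embedded minimal hypersurface with finite total curvature and at most two ends. By \eqref{eq:morrey} it has two ends, asymptotic to $\{z=\pm h\}$. By Theorem \ref{thm:schoen}, $V$ is this pair of hyperplanes or a horizontal translate of $\Si$.

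The sequences were arbitrary. It follows that, for very negative $t$, the slice $M_t$ is a normal graph over $\Si_{p(t)}$, where the $p_j$ are the barycenters of Definition \ref{def:necks}, with $d\to\infty$ and $\|\vp\|_{C^k}\to0$. The number $N$ of necks is finite because the total curvature is bounded. It is locally constant in $t$ because all the limits are static, and it is positive because $M_t$ is connected. By Proposition \ref{prop:finite} and the Sobolev inequality, $\vp$ is bounded in $\dot H^1$.

\emph{Step 2: no energy away from the necks.} Let $u=u_\pm$, let $\vartheta$ be as in Lemma \ref{lem:force}, and put $f=(\partial_t-\Delta)(\vartheta u)$. Then $f$ is bounded, and $|f|\le|Du|^2|D^2u|$ for $\rho\ge3$. So $\|f\|_{L^1}\le C$. Since $\vartheta u$ is bounded in $L^{2n/(n-2)}$,
\[
D(\vartheta u)(t)=\int_0^\infty De^{\tau\Delta}f(t-\tau)\,d\tau .
\]
The part $\tau\ge K$ has norm at most $C\int_K^\infty\tau^{-1/2-n/4}d\tau=CK^{1/2-n/4}$. In the part $\tau\le K$, split $f$ at $\rho=R$. The outer piece contributes at most $CK^{1/2}\sup_{\rho\ge R}|Du|$, with the supremum taken over $[t-K,t]$. The necks move with bounded speed, so the norm on $\{\rho\ge2R\}$ of the contribution of the inner piece tends to zero as $R\to\infty$. Letting $t\to-\infty$, then $R\to\infty$, and then $K\to\infty$, we get
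\[
\lim_{R\to\infty}\limsup_{t\to-\infty}\int_{\rho\ge2R}|Du|^2=0 .
\]
Together with Step 1, this gives $\|\nabla\vp\|\to0$.
\end{proof}

\subsection{Convergence to a central configuration}
\begin{proof}[Proof of Theorem \ref{thm:class}]
The equivalence follows from Lemma \ref{lem:blowdown} and Proposition \ref{prop:finite}. By Proposition \ref{prop:res} and \eqref{eq:coer}, both $\cD$ and $b$ tend to zero as $t\to-\infty$. So \eqref{eq:Db} and \eqref{eq:coer} give
\begin{equation}\label{eq:anc}
\cD(t)=\int_{-\infty}^tX,\qquad\cD\le C\cD'+Cd^{2-n},\qquad\|\nabla\vp\|^2\le C\cD+Cd^{2-n}.
\end{equation}

\emph{Case 1: $N\ge2$.} We first note that $|DU|\ge cd^{1-n}$. Otherwise scale so that $d=1$, center at a closest pair, pass to a limit, and discard the points that escape to infinity. This produces a critical point of $U$ with at least two points, contradicting $p\cdot DU=(2-n)U<0$.

Let $V=U^{-n/(n-2)}$, so that $V\asymp d^n$ and $|DV|\le Cd^{n-1}$. Along solutions of $p'=\frac nhDU$ we then have $-C\le V'\le-c$. Fix a very negative $t_0$ and a small $c_1>0$, and put $t_{k+1}=t_k-c_1d(t_k)^n$. On $[t_{k+1},t_k]$, Proposition \ref{prop:motion} applies with $\delta$ as small as we wish. By Gronwall's inequality, $p$ stays within $C\delta d(t_k)$ of an exact solution there. Hence $V(t_{k+1})-V(t_k)\asymp t_k-t_{k+1}$. Summing gives $d\asymp|t|^{1/n}$. So $|t_k|$ grows geometrically, and since $|p(t_{k+1})-p(t_k)|\le d(t_k)$ we get $|p|\le C|t|^{1/n}$. Thus $\xi$ stays in a compact set of configurations of distinct points.

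Integrating \eqref{eq:anc} as in \eqref{eq:gron} now gives \eqref{eq:rate}. By Corollary \ref{cor:ode},
\[
\frac{d\tilde\xi}{ds}=D\Phi(\tilde\xi)+O(e^{s/2}).
\]
We conclude by the \L ojasiewicz argument, as in \cite{HT}. For large $C_1$, the function $G=\Phi(\tilde\xi)+C_1e^s$ satisfies $G'\ge\frac12(|D\Phi|^2+e^s)$. So $G$ decreases to a limit $G_\infty$ as $s\to-\infty$. The limit points of $\tilde\xi$ form a compact set of critical points on which $\Phi=G_\infty$. Since $\Phi$ is analytic, $|\Phi-G_\infty|^\gamma\le C|D\Phi|$ near this set, for some $\gamma\in[\frac12,1)$. Therefore
\[
\frac d{ds}(G-G_\infty)^{1-\gamma}\ge c\big(|D\Phi|+e^{s/2}\big)\ge c\Big|\frac{d\tilde\xi}{ds}\Big| .
\]
So $\tilde\xi$ has finite length, and $\xi$ converges to a central configuration. The total curvature converges by \eqref{eq:tc}.

\emph{Case 2: $N=1$.} Here $d=\infty$, so $\cD$ and $\|\nabla\vp\|$ decay exponentially by \eqref{eq:anc}. By interpolation, so do $\|\vp\|_{C^k}$ and $|p'|$. After a translation, $M_t$ is therefore the normal graph of a function $u$ over the fixed catenoid $\Si$. Since $\|u_t\|\le CX^{1/2}$, we have $\|u\|_{C^3}+\|u\|\le Ce^{ct}$.

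The rest is a spectral argument of the kind used in \cite{CM,Hu}. Let $\phi_1$ be the normalized ground state, with $(\Delta+|A|^2)\phi_1=\mu_1\phi_1$, and take $0<c\le\mu_1$. Let $u,\tilde u$ be two solutions on $(-\infty,t_0]$ whose $C^3$ and $L^2$ norms are at most $\eta e^{c(t-t_0)}$. Write $u-\tilde u=v_1\phi_1+v^\perp$ with $v^\perp\perp\phi_1$, and put $m=\sup_t\|u-\tilde u\|$. The difference solves the Jacobi heat equation up to terms whose coefficients are $O(\eta e^{c(t-t_0)})$ in $C^1$. We have $Q(v^\perp,v^\perp)\ge0$ and $\|\nabla v^\perp\|^2\le Q(v^\perp,v^\perp)+Cm^2$. It follows that
\[
|v_1'-\mu_1v_1|\le C\eta m,\qquad(\|v^\perp\|^2)'\le C\eta e^{c(t-t_0)}m^2 .
\]
If $v_1(t_0)=0$, these give $m^2\le C\eta m^2$, and so $u=\tilde u$ for small $\eta$.

By \cite[Section 5.2]{CHL}, the two mean convex flows out of $\Si$ have profiles $\pm ae^{\mu_1t}\phi_1+O(a^2e^{2\mu_1t}\phi_1)$, with the error measured in local $C^{2,\alpha}$ norms. Consider their time translates which obey the above bound, together with the zero solution. Their $\phi_1$-components at $t_0$ fill a neighborhood of $0$ that is independent of $t_0$. For very negative $t_0$, our flow therefore coincides with one of them.
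\end{proof}

\section{Ancient solutions in $\R^3$}\label{sec:R3}
Now let $n=2$, $N=g+1$, $\R^2=\mathbb C$ and $\Si=\{|y|=\cosh z\}$. We follow the scheme of Section \ref{sec:exist}, with the energy localized at the parabolic scale. All flows are invariant under $z\mapsto-z$, $y\mapsto\bar y$ and $y\mapsto e^{2\pi i/N}y$.

\subsection{The model surfaces}
For $0<a\ll\ell$ let $p_j=\ell e^{2\pi ij/N}$. The model surface is $\{|z|=u_0(y)\}$, where
\[
u_0=a\operatorname{arccosh}\frac\rho a\quad\text{for }a\le\rho\le\sqrt{a\ell},\qquad u_0=a\log\frac{2|y^N-\ell^N|}{Na\ell^{N-1}}\quad\text{for }\rho\ge2\sqrt{a\ell},
\]
and a cutoff interpolates between the two expressions. For $\rho\ge2a$ and $k\ge1$ we have $|D^ku_0|\le C_ka\rho^{-k}$. The mean curvature satisfies $|H_0|\le Ca(a/\ell)^{1/2}\rho^{-2}$.

Fix a vector field $Z$ along $\Si$, invariant under its symmetries, with $Z\cdot\nu=1$, which is normal near the waist and vertical for $|y|\ge\frac32$. We describe a surface near the model as $p_N+a(x+\vp(x)Z(x))$, $x\in\Si$, around $p_N$, and as $|z|=u=u_0+v$ over $\{\rho\ge2a\}$. As before, $p_N=\ell$ is the barycenter of the hole. Put
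\[
\langle\vp\rangle=\|\vp\|_{C^2(\{|y|\le2\})}+\sup_{\rho\ge2a}\big(|Dv|+a|D^2v|\big),\qquad b=\frac1a\int H\,\psi\Big(\frac{x-p_N}a\Big)d\mu .
\]
Here $\psi$ is rotationally symmetric and even in $z$, with $Q(\psi,\psi)<0$. It can be supported in $\{|y|<2\}$, because $x\cdot\nu=z\tanh z-1$ changes sign there.

Let $\zeta(y)\ge0$ equal one near the necks. Denote by $\cR$ the weighted area $\int\zeta\,d\mu$ minus its first order Taylor polynomial in $(\vp,v)$ at the model. Over $\{\rho\ge2a\}$ the integrand of $\cR$ is comparable to $\zeta|Dv|^2$, by the convexity of $W$. The same definitions apply to graphs over $\Si$ itself, with $a=1$ and $\zeta=1$. In that case we write $\cR_\Si(\vp)$, and we put $\|\vp\|_*^2=\int_\Si|\nabla\vp|^2+|A|^2\vp^2$.

\begin{lemma}\label{lem:cat2}
Let $\vp$ be a function on $\Si$, even in $z$, with $\|\vp\|_*<\infty$ and $\langle\vp\rangle\le\eta$ for a small $\eta$. Suppose that the hole of its graph has barycenter zero. If $b=0$, then $\cR_\Si(\vp)\ge c\|\vp\|_*^2$. If the graph is minimal, then $\vp=0$.
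\end{lemma}

\begin{proof}
The Gauss map identifies the space $\{\|\vp\|_*<\infty\}$ with $H^1(\mathbb S^2)$, in which $C_c^\infty(\Si)$ is dense. It identifies $Q$ with $\int_{\mathbb S^2}|\nabla\vp|^2-2\vp^2$. So $Q$ has index one, and its even kernel is spanned by the horizontal components of $\nu$. As in Lemma \ref{lem:energy}, the hypotheses give $|Q(\vp,\psi)|+|\int_S\vp y|\le C\eta\|\vp\|_*$. Hence $Q(\vp,\vp)\ge c\|\vp\|_*^2$. Taylor expansion gives
\[
\cR_\Si(\vp)=\tfrac12Q(\vp,\vp)+O(\eta)\|\vp\|_*^2,\qquad\cR_\Si'(\vp)\vp=Q(\vp,\vp)+O(\eta)\|\vp\|_*^2 .
\]
If the graph is minimal, then $b=0$, and $\cR'_\Si(\vp)=0$ by density.
\end{proof}

\subsection{A priori estimates}
Put $r=|t|^{1/2}$, $L=\log r$ and $\ell_*=r\sqrt{2g/L}$. Let $\Theta(t)$ be the mean of $u$ on $\{|y|=r\}$. We define $a=a(t)<\ell$ by
\begin{equation}\label{eq:a}
\Theta=a\Lambda,\qquad\Lambda=\log\frac{2r^N}{Na\ell^{N-1}} .
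\end{equation}
This says that $v$ has mean zero on $\{|y|=r\}$. Set
\begin{align*}
\cN^2&=\int_{\Si\cap\{|y|\le2\}}\big(|\nabla\vp|^2+\vp^2\big)+a^{-2}\int_{\{\rho\ge2a,\ |y|\le r\}}|Dv|^2,\\
\mathcal F&=\sup_{|y|\ge r/2}\frac{|y|}a\Big(\frac r{|y|}\Big)^{1/10}\big(|Dv|+|y||D^2v|\big).
\end{align*}
Start the flow at time $-T$ from the surface with parameters $(a_0,\ell_0)$, $\vp=\alpha\psi$ and $v=0$. Call it \emph{admissible} on $[-T,t_1]$ if on this interval
\[
\langle\vp\rangle<\eta,\qquad\cN<1,\qquad\mathcal F<1,\qquad\tfrac12<\ell/\ell_*<2,\qquad\tfrac12<a<L^N .
\]
Below, $o(1)$ is bounded by a function of $t$ which tends to zero as $t\to-\infty$ and does not depend on $T$, $t_1$ or the flow. We verify such bounds along arbitrary sequences of flows and times.

\begin{proposition}\label{prop:R3}
Let the flow be admissible on $[-T,t_1]$, with $t_1$ sufficiently negative. Suppose that $b=0$, $a=1$ and $\ell=\ell_*$ at time $t_1$. Then on $[-T,t_1]$
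\[
\langle\vp\rangle+\cN+\mathcal F=o(1),\qquad\frac\ell{\ell_*}=1+o(1),\qquad\frac{aL}\Theta=1+o(1),\qquad\frac{d\log\Theta}{d\log L}=N+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: slow variation.} Admissibility gives $\Lambda=L+O(\log L)$, which is the third assertion. From $\mathcal F<1$ we get $|\Theta'|\le Ca/|t|$. Hence $a(\tau)/a(t)=1+o(1)$ when $\tau\asymp t$, and $a(\tau)\le2a(t)(\tau/t)^{1/100}$ for $\tau\le t$. The curvature and its derivatives are bounded at scale $a$.

\emph{Step 2: the localized energy.} Fix $t$. Let $I=[2t,t/2]\cap[-T,t_1]$ and $\zeta=\chi(|y|/8r(t))$, and write $X=\int\zeta H^2d\mu$. The excess of the model over $\{\rho\le\sqrt{a\ell}\}$ is explicit, and the rest is computed by Green's formula. At a time $\tau\in I$ the result is
\[
\cE(\tau)=2\pi N\Big(\frac{\Theta^2}\Lambda+Na^2\log\frac{r(t)}{r(\tau)}+c_\chi a^2\Big)+o(a^2),
\]
where $c_\chi$ depends only on $\chi$ and $N$. The first variation is $2\int\zeta H_0v-2\int v\,Du_0\cdot D\zeta/W(Du_0)$. The means of $|v|$ on dyadic annuli about the necks are $O(aL)$ on the support of $\zeta$, so $\int\zeta|H_0v|=o(a^2)$. Using also \eqref{eq:area}, we obtain
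\begin{equation}\label{eq:E2}
\int\zeta\,d\fe=\cE+\cR+O(a^2\mathcal F)+o(a^2),\qquad\frac d{d\tau}\int\zeta\,d\fe=-X+O\Big(\frac{a^2}{|t|}\Big).
\end{equation}
On $I$, the function $\Theta$ varies by $O(a)$ and $\Lambda$ by $O(1)$, so $\cE$ varies by $O(a^2)$. Since $\cR=O(a^2)$,
\begin{equation}\label{eq:diss2}
\int_IX\le Ca^2 .
\end{equation}

Call $\tau\in I$ \emph{quiet} if $X(\tau)\le|t|^{-1/2}$. The other times have measure $o(|t|)$. At quiet times, all pointed limits at scale $a$ with base points in $\{|y|\le r\}$ are minimal. At the necks the limit is $\Si$, by Lemma \ref{lem:cat2}. Elsewhere it is an entire minimal graph with bounded slope and finite Dirichlet energy, hence a horizontal plane.

\emph{Step 3: the far field.} Let $\vartheta$ be the cutoff of Lemma \ref{lem:force}, evaluated at $\rho/a$. Extend $\vartheta u$ and $a$ to times before $-T$ as constants in time, and put $f=(\partial_t-\Delta)(\vartheta u)$. We have $|\ell'|\le C\sup_{\rho\le2a}|H|$, and $a'=o(1/a)$ by \eqref{eq:a}. So $|f|\le C/a$ for $\rho\le3a$.

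For $\rho\ge3a$ and times after $-T$ we have $|f|\le|Du|^2|D^2u|$. The integral of this over $\{|y|\ge r/2\}$ is $o(a)$, since $\mathcal F<1$. On the remaining region, use units with $a=1$. Interpolation gives $|f|\le C(\int_B|Du|^2)^{4/3}$ on unit discs $B$. Summing over a cover,
\[
\int_{\rho\ge K}|f|\le CK^{-2/3}+C\sup_B\Big(\int_B|Dv|^2\Big)^{1/3}+o(1).
\]
Thus $\|f\|_{L^1}\le Ca$ at all times. At quiet times the supremum is $o(1)$, and near each neck $f$ converges to $-\Delta(\vartheta\operatorname{arccosh}|y|)$. So at quiet times the measures $a^{-1}r^2f(ry)\,dy$ converge tightly to $-2\pi N\delta_0$. The same holds before $-T$, where $f=-\Delta(\vartheta u_0)$.

Now use $D(\vartheta u)(t)=\int_0^\infty De^{\tau\Delta}f(t-\tau)\,d\tau$. For $R\ge r$, Step 1 gives
\[
\int_{B_R}|D(\vartheta u)|\le Ca\int_0^\infty\min\{\tau^{-1/2},R^2\tau^{-3/2}\}\Big(1+\frac\tau{r^2}\Big)^{1/100}d\tau\le CaR\Big(\frac Rr\Big)^{1/50}.
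\]
By dominated convergence, $a^{-1}r\,D(\vartheta u)(ry)\to Ny/|y|^2$ as distributions. If $|y|=R\ge\e r$, the cylinder $B_{R/2}(y)\times[t-R^2,t]$ contains no neck, and $u$ has bounded slope there. Interior estimates, taken up to the initial time if necessary, give
\[
R^k|D^ku|\le C_{\e,k}\,a(1+R/r)^{1/50},\qquad k\ge1 .
\]
So the convergence is smooth away from the origin. The model has the same limit, since $\ell=o(r)$. Hence $\mathcal F=o(1)$, and $v(r\,\cdot)/a\to0$ locally away from the origin. On $\{|y|=r\}$ we get $u_t=o(a/r^2)$ and $y\cdot Du=(N+o(1))a$. Therefore $d\Theta/dL=(N+o(1))a$, which is the last assertion.

\emph{Step 4: smallness at most times.} Extended across the holes, $v(r\,\cdot)/a$ is bounded in $H^1(B_4)$. By Step 3 and Rellich's theorem, $\|v\|_{L^2(B_{4r})}=o(ar)$. Multiply $H-H_0$ by $\zeta v$ and integrate by parts over $\{\rho\ge2a\}$. At quiet times the boundary term is $o(a^2)$, and so is the term containing $D\zeta$. Hence
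\[
\int\zeta|Dv|^2\le o(ar)X^{1/2}+o(a^2).
\]
Together with \eqref{eq:diss2}, this gives
\begin{equation}\label{eq:most}
\int_I\cN^2=o(|t|).
\end{equation}

\emph{Step 5: the law of motion.} Let $\zeta_1$ be the test function of Lemma \ref{lem:force}, with $e=1\in\mathbb C$, $q=\ell(t)$ and $d_0=d(t)\asymp\ell$. For $\rho\ge2a$ the density of $\fe$ is $2(W-1)$. Replacing $u$ by $u_0$ changes $\fe$ on $\operatorname{spt}\zeta_1$ by $O(a^2\sqrt L)$ in total variation, since $\cN<1$. As long as $|\ell(\tau)-q|\le d_0/100$, it follows that
\[
\int\zeta_1\,d\fe=2\pi a^2L\big(\ell(\tau)-q+o(\ell)\big).
\]
The function $u_0$ is harmonic on the support of $D^2\zeta_1$, and the gradient of its regular part at $p_N$ is $ag/2\ell$. The stress computation in Lemma \ref{lem:force} gives
\[
\frac d{d\tau}\int\zeta_1\,d\fe=-\frac{2\pi a^2}\ell\big(g+O(\cN)+o(1)\big)+O(\ell X).
\]
Recall that $|t|\asymp\ell^2L$. By \eqref{eq:diss2}, \eqref{eq:most} and a continuity argument, for $\tau\in I$ with $|\tau-t|\le c|t|$ we have
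\begin{equation}\label{eq:ell}
\ell(t)^2-\ell(\tau)^2=2g(\tau-t)/L+o(|t|/L).
\end{equation}
The function $\ell_*$ satisfies the same relation. Summing over a geometric sequence of intervals from $t$ to $t_1$ gives $\ell/\ell_*=1+o(1)$.

\emph{Step 6: smallness at all times.} By \eqref{eq:most}, there are $t_-\le t\le t_+$ in $I$ with $t_+-t_-=o(|t|)$ and the following two properties. Either $\cN(t_-)=o(1)$ or $t_-=-T$. Either $\cN(t_+)=o(1)$ or $t_+=t_1$.

At time $-T$ we have $\cR=Na^2\cR_\Si(\alpha\psi)\le0$. So in both cases $\cR(t_-)\le o(a^2)$. At time $t_1$ we have $b=0$. So in both cases $b(t_+)=o(1)$. The outer integrand of $\cR$ is nonnegative. Hence every limit $\vp_\infty$ of the profiles at a neck satisfies
\begin{equation}\label{eq:fatou}
N\cR_\Si(\vp_\infty)\le\liminf a^{-2}\cR .
\end{equation}
Lemma \ref{lem:cat2} now gives $\cR(t_+)\ge-o(a^2)$.

On $[t_-,t_+]$ the function $\Theta$ varies by $o(a)$, and $\Lambda$ varies by $o(1)$ because of \eqref{eq:ell}. So $\cE$ varies by $o(a^2)$. From \eqref{eq:E2} and $\mathcal F=o(1)$ we conclude that
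\begin{equation}\label{eq:short}
\int_{t_-}^{t_+}X=o(a^2),\qquad\cR(t)\le o(a^2).
\end{equation}
As in \eqref{eq:Db}, $|(b^2)'|\le Ca^{-2}X$. Thus $b(t)=o(1)$. By \eqref{eq:fatou} and Lemma \ref{lem:cat2}, the profiles at time $t$ converge to zero. So the part of $\cR(t)$ over $\{\rho\le2a\}$ is $o(a^2)$, and then \eqref{eq:short} gives $\cN(t)=o(1)$. Interpolation and $\mathcal F=o(1)$ give $\langle\vp\rangle=o(1)$.
\end{proof}

\subsection{Ancient solutions of every genus}
\begin{proof}[Proof of Theorem \ref{thm:R3}]
For fixed $T$, the displacement of the flow is bounded. So interior estimates give $|D^ku|\le C|y|^{-k}$ near spatial infinity, locally uniformly in $(\alpha,a_0,\ell_0)$. Hence $\mathcal F$ is continuous in the data, and admissibility is an open condition.

Let $t_*$ be sufficiently negative, and consider $\Psi_t=(b,\,a-1,\,\ell-\ell_*)$ for $t\le t_*$. At a zero of $\Psi_{t_1}$, Proposition \ref{prop:R3} gives $\frac34\le a\le2(L/L(t_1))^{N-1/2}$, and it improves all the other conditions for admissibility. So the zero set is compact. At $t=-T$ we have $\Psi=(b,\,a_0-1,\,\ell_0-\ell_*)$ with $b=Q(\psi,\psi)\alpha+O(\eta|\alpha|)$, which has degree $-1$. As in Section \ref{sec:exist}, $\Psi_{t_*}$ has a zero.

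Letting $T\to\infty$, we obtain an ancient flow which satisfies the conclusions of Proposition \ref{prop:R3}. These give the convergence of the necks and the asymptotics of $\ell$ and $a$. The maximum principle gives $u\ge\frac12$ on $\{\rho\ge2a\}$ for the approximating flows, so the limit is embedded. It consists of two sheets joined by $N$ necks, so it has genus $g$ and two ends. Its area ratios are bounded, and by Step 3 its tangent flow at $-\infty$ is a double plane. So its entropy is two.

It remains to compute the total curvature. The region $\{|y|\ge r/2\}$ contributes $o(1)$, since $\mathcal F<1$. Elliptic estimates on discs of radius $a$ give
\[
\int_{\{\rho\ge Ka,\ |y|\le r/2\}}|A|^2\le CK^{-2}+C\cN^2+C\int_{\{|y|\le r\}}H^2+o(1).
\]
In Step 6 we may take $t_-\le t-a^2$. The linear equation for $H$ and \eqref{eq:short} then bound the last integral by $Ca^{-2}\int_{t-a^2}^tX=o(1)$. Since each neck converges to $\Si$ and $\int_\Si|A|^2=8\pi$, the total curvature tends to $8\pi N$.
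\end{proof}

\end{document}
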